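\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{rema}[lemma]{Remark}

\newcommand{\mr}{\mathrm}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcV}{\mathcal{V}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbH}{\mathbb{H}}
\newcommand{\mbK}{\mathbb{K}}
\newcommand{\mbZ}{\mathbb{Z}}

\begin{document}

\title[Generic ordinariness of symmetric power $L$-functions]
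{Generic ordinariness of \\ symmetric power $L$-functions of \\ elliptic curves over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The symmetric power $L$-functions of an elliptic curve over a function field of characteristic $p$ are polynomials, and one may ask when their Newton polygons coincide with the corresponding Hodge polygons. We answer this question for a general elliptic curve whose height is prime to $p \geq 5$ and exceeds half the genus of the base. The two polygons for the $n$-th symmetric power coincide if and only if $n \leq p-1$ and all cuspidal eigenforms of level one and weight $n+2$ are ordinary at $p$. More precisely, we determine all the generic slopes for $n \leq p-1$. The proof rests on a transversality theorem for the de Rham cohomology of symmetric powers: once the forms of level one are removed, every horizontal subspace is transversal to the Hodge filtration.
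\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\subsection{Newton and Hodge polygons of symmetric powers}

Let $p \geq 5$ be a prime, $q = p^r$, and $B$ a smooth projective geometrically connected curve of genus $g$ over $\mbF_q$. An elliptic curve $E$ over its function field has a minimal equation
\begin{align} \label{EqW}
y^2 = x^3 + ax + b, \qquad a \in H^0(B, \mcL^{4}), \quad b \in H^0(B, \mcL^{6}),
\end{align}
where $\mcL$ is a line bundle. The integer $d := \deg \mcL$ is the \emph{height} of $E$. Suppose that $d>0$ and that the discriminant has only simple zeros. For each $n \geq 1$, the Euler product
\begin{align}
L(\Sym^n E, T) := \prod_{x \in |B|} \det\bigl(1 - T^{\deg x}\, \mr{Frob}_x \bigm| (\Sym^n H^1_\ell(E))^{I_x}\bigr)^{-1}
\end{align}
is then a polynomial in $\mbZ[T]$ of degree $12nd + (n+1)(2g-2)$, and its reciprocal roots are permuted by $\alpha \mapsto q^{n+1}/\alpha$ (cf.~\cite{De2}). Their $p$-adic valuations, normalized by $v(q) = 1$, are called its \emph{slopes}.

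The Hodge numbers of the corresponding cohomology group in characteristic zero are
\begin{align} \label{EqHodge}
h^0 = h^{n+1} = nd + g-1, \qquad h^1 = \cdots = h^n = 10d + 2g-2.
\end{align}
We say that $L(\Sym^n E, T)$ is \emph{ordinary} if each $j \in \{0, \ldots, n+1\}$ is a slope of multiplicity $h^j$, i.e., if its Newton polygon is the Hodge polygon. The following question is the subject of this paper:
\begin{quote}
{\it For which pairs $(p, n)$ is $L(\Sym^n E, T)$ ordinary for a general $E$?}
\end{quote}

The problem of generic ordinariness goes back to Mazur's work on the Hodge bound \cite{Maz}. Koblitz \cite{Koz} treated the slope zero part for curves and complete intersections, Illusie \cite{Ill} proved that general complete intersections are ordinary, and Wan \cite{Wan} studied toric exponential sums. For $n=1$, the question concerns the ordinariness of a general elliptic surface; see \cite{LLSTT} for a related generic statement, on $\mu$-invariants. The crystalline cohomology of higher symmetric powers and its Hodge bound were studied by Scholl \cite{Sch} and Ogus \cite{Og1}, with modular curves in view. The theorem of Drinfeld and Kedlaya \cite{DK} bounds the gaps between generic slopes in an indecomposable family, but it does not give their multiplicities. We know of no earlier answer to the question for general $n$.

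\subsection{Main results}

There is an obstruction which does not depend on $E$. Let $s$ be the dimension of the space of cusp forms of level one and weight $n+2$. For a normalized eigenform $f$ in this space, let $\alpha_f, \beta_f$ be the roots of $X^2 - a_p(f) X + p^{n+1}$, and call $f$ \emph{ordinary} if $a_p(f)$ is a $p$-adic unit. Pulling back along the classifying map of $E$ produces a factorization
\begin{align} \label{EqFactor}
L(\Sym^n E, T) = L^{\mr{new}}(\Sym^n E, T) \cdot \prod_f (1 - \alpha_f^r T)(1 - \beta_f^r T).
\end{align}
Our first result states that, for $n \leq p-1$, the first factor is generically ordinary. Denote by $\mcW_{g,d}$ the moduli stack over $\mbF_p$ of the collections $(B, \mcL, a, b)$ as in (\ref{EqW}). It is smooth and irreducible when $2d > g$.

\begin{intthm} \label{ThA}
Suppose that $2d > g$ and $1 \leq n \leq p-1$. If $s > 0$, suppose also that $p \nmid d$. Then there exists a dense open substack $\mcU \subseteq \mcW_{g,d}$ such that, for every power $q$ of $p$ and every $E \in \mcU(\mbF_q)$, the slopes of $L^{\mr{new}}(\Sym^n E, T)$ are as follows:
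\begin{itemize}
\item $0$ and $n+1$, each with multiplicity $nd + g - 1 - s$;
\item $1, 2, \ldots, n$, each with multiplicity $10d + 2g-2$.
\end{itemize}
\end{intthm}

The bound on $n$ is exactly the one needed to answer the question.

\begin{intthm} \label{ThB}
Suppose that $2d > g$ and $p \nmid d$, and let $n \geq 1$ be arbitrary. For $E$ general in $\mcW_{g,d}$, the following conditions are equivalent:
\begin{itemize}
\item[(a)] $L(\Sym^n E, T)$ is ordinary;
\item[(b)] $n \leq p-1$, and every cuspidal eigenform of level one and weight $n+2$ is ordinary at $p$.
\end{itemize}
\end{intthm}

Over the rational function field the hypothesis $2d > g$ is automatic. For $n \leq 9$, and for odd $n$, there are no cusp forms, so (b) just says that $p > n$. On the other hand, (b) fails for $(p, n) = (59, 14)$, since the eigenform of weight $16$ is not ordinary at $59$ (cf.~\cite{Buz}).

\begin{rema}
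When $g>0$, the curve $B$ varies in $\mcW_{g,d}$, and we make no assertion for an arbitrary fixed $B$. For $n \geq p$ we compute the generic multiplicity of the slope $0$ (cf. Proposition \ref{PropUnit}), but not the entire generic Newton polygon.
\end{rema}

\subsection{Outline of the proof}

Modulo $p$, the cohomology underlying $L^{\mr{new}}$ carries the Hodge filtration and the conjugate filtration. Ordinariness amounts to their being opposite, and the conjugate filtration is horizontal for the Gauss--Manin connection. We prove that, at the generic point of $\mcW_{g,d}$, \emph{every} horizontal subspace $N$ is transversal to the Hodge filtration (cf. Theorem \ref{ThTrans}). In particular, we never have to exhibit an ordinary example.

Let $R$ be the ramification divisor of the classifying map of $E$. The Hodge pieces of degrees $1, \ldots, n$ and the tangent space of the moduli space are all direct sums of lines indexed by $R$, and the infinitesimal variation of Hodge structure is pointwise multiplication. If transversality fails, we obtain nonzero classes $\alpha \in N \cap \Fil^i$ and $\beta \in N^\perp \cap \Fil^{n+2-i}$, and horizontality shows that their product vanishes on $R$. Since $R$ is irreducible at the generic point, one of the two factors vanishes there. This produces a horizontal subspace of the last step of the Hodge filtration. An induction on the weight shows that such a subspace consists of forms of level one.

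Two ingredients have precedents. For $n=1$ over $\mathbb{C}$, the description of the derivative of the period map by the points of $R$ is found in the work of Cox--Donagi \cite{CD} and Shepherd-Barron \cite{SB}. The comparison of the horizontal conjugate filtration with the Kodaira--Spencer map goes back to Katz \cite{Ka1}, and Ogus used it to study Hasse loci \cite{Og2}.

\subsection{Notation and Conventions}

We fix $p \geq 5$, an embedding $\overline{\mathbb{Q}} \subseteq \overline{\mathbb{Q}}_p$, and integers $g \geq 0$ and $d$ with $2d > g$. Until \S\,\ref{SSlast} we assume $1 \leq n \leq p-1$. All base rings are noetherian $\mbZ_p$-algebras. Curves are smooth and proper with geometrically connected fibers, and $\Omega$ denotes the sheaf of relative differentials. We write $\mcL^m$ for $\mcL^{\otimes m}$.

Denote by $\mcM := [(\mathbb{A}^2 \setminus \{0\})/\mathbb{G}_m]$, with weights $(4,6)$, the moduli stack of stable one-pointed curves of genus one over $\mbZ_p$. It is a tame stack, so Serre duality holds on it.

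%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Weierstrass data and their deformations}

In this section we construct the family used throughout the paper. We show that its ramification points are conjugate over the generic point and can be moved independently.

\subsection{Simple Weierstrass data}

A \emph{Weierstrass datum} over a ring $A$ is a collection $(B, \mcL, a, b)$ as in (\ref{EqW}), where $B$ is a curve of genus $g$ over $A$ and $\mcL$ has degree $d$. We associate to it the sections
\begin{align}
\Delta &:= 4a^3 + 27 b^2 \in H^0(B, \mcL^{12}), \\
w &:= 2a\, db - 3b\, da \in H^0(B, \mcL^{10} \otimes \Omega). \notag
\end{align}
The expression for $w$ is independent of the local trivialization of $\mcL$ used to compute it.

\begin{defi}
The datum is \emph{simple} if the zero schemes $D$ of $\Delta$ and $R$ of $w$ are finite \'etale over $A$.
\end{defi}

For a simple datum, $\deg D = 12d$ and $\deg R = 10d + 2g-2$. The sections $a, b$ have no common zero, so they define a finite morphism $B \to \mcM$. The identity $a\, d\Delta - 3 \Delta\, da = 27 b w$ shows that $D \cap R = \emptyset$.

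Let $(\mcH, \nabla)$ be the first logarithmic de Rham cohomology of the curve (\ref{EqW}). It is a rank $2$ bundle on $B$ with a logarithmic connection along $D$ and a horizontal symplectic form. Its Hodge filtration has $\gr^1 = \mcL$ and $\gr^0 = \mcL^{-1}$. By the classical Picard--Fuchs equation, the Kodaira--Spencer map $\mcL \to \mcL^{-1} \otimes \Omega(D)$ is multiplication by
\begin{align} \label{EqKS}
c\, w/\Delta,
\end{align}
for a constant $c \in \mbZ[1/6]^\times$. All these objects are pulled back from $\mcM$. Hence the same formula holds for absolute differentials, with $w$ replaced by the absolute form $\widetilde{w} := 2a\,db - 3b\,da$.

\subsection{A versal family} \label{SSversal}

The stack of pairs $(B, \mcL)$ is smooth over $\mbZ_p$ with irreducible fibers. Choose an affine scheme $Y$, smooth over this stack, whose special fiber is irreducible. Since $4d \geq 2g+2$, the spaces $H^0(B, \mcL^4) \oplus H^0(B, \mcL^6)$ form a vector bundle over $Y$, and the $2$-jets of $a$ and $b$ at any given point can be prescribed freely.

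Each of the conditions $\Delta = \Delta' = 0$ and $w = w' = 0$ has codimension $2$ in the space of such jets. For the second, note that $w' = 2ab'' - a'b' - 3ba''$. It follows that a general datum is simple. We fix an affine open subscheme $S$ of the vector bundle, with nonempty special fiber, over which the datum is simple. The morphism $S_{\mbF_p} \to \mcW_{g,d}$ is smooth. Let $\mbK$ be the function field of $S_{\mbF_p}$.

If $\partial$ is a derivation of $\mbK$ and $\widetilde{\partial}$ is a local lift to $B_\mbK$, then
\begin{align}
\kappa(\partial) := \bigl(c\, \widetilde{w}(\widetilde{\partial})/\Delta\bigr)\big|_{R} \in H^0(R_\mbK, \mcL^{-2})
\end{align}
does not depend on the lift, because $w$ vanishes on $R$.

\begin{prop} \label{PropR}
\begin{itemize}
\item[(i)] $R_\mbK$ is the spectrum of a field.
\item[(ii)] The $\mbK$-linear map $\kappa \colon \mr{Der}(\mbK) \to H^0(R_\mbK, \mcL^{-2})$ is surjective.
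\end{itemize}
\end{prop}

\begin{proof}
Consider $\{w = 0\}$ as a hypersurface in the pull-back of our vector bundle to the irreducible scheme $B_{Y_{\mbF_p}}$. Its fiber over each point is defined by the quadratic form $2ab' - 3ba'$, of rank $4$. Hence it is flat over $B_{Y_{\mbF_p}}$ with geometrically irreducible fibers, and so it is irreducible. This proves (i).

For (ii), work at a geometric point of $S_{\mbF_p}$. Take $x \in R$, a local coordinate $z$ at $x$, and a trivialization of $\mcL$ near $x$. Put $\xi := z^{-1} \partial_z$. Then $w(\xi)$ is regular and nonzero at $x$. We can write
\begin{align*}
(\xi a, \xi b) = \lambda \cdot (4a, 6b) + (a_1, b_1)
\end{align*}
with $\lambda$ rational and $a_1, b_1$ regular at $x$: take $\lambda = \xi a/4a$ if $a(x) \neq 0$, and $\lambda = \xi b/6b$ otherwise. On a punctured neighborhood of $x$, the infinitesimal automorphism of $(B, \mcL)$ given by $\xi$ and $\lambda$ identifies $(a + \epsilon a_1, b + \epsilon b_1)$ with $(a,b)$. We may therefore glue this local deformation to the trivial deformation over $B \setminus \{x\}$.

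By versality, the resulting deformation comes from a tangent vector of $S_{\mbF_p}$. Its image under $\kappa$ vanishes on $R \setminus \{x\}$. It is nonzero at $x$, since $2ab_1 - 3ba_1 = w(\xi)$. As $x$ is arbitrary, (ii) follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The parabolic de Rham cohomology of symmetric powers}

This section describes the Hodge filtration, the duality and the graded Gauss--Manin connection. For modular curves, where $R$ is empty, the first two are treated in \cite{Sch}.

\subsection{The Hodge filtration and duality}

Fix a simple datum over $A$ and put $\mcV := \Sym^n \mcH$. Then $\gr^j \mcV = \mcL^{2j-n}$ for $0 \leq j \leq n$. Since $n < p$, the symplectic form induces a perfect pairing on $\mcV$. Consider the filtered complex
\begin{align}
\mcC &:= [\mcV \xrightarrow{\nabla} \mcV \otimes \Omega(D)], \\
\Fil^j \mcC &:= [\Fil^j \mcV \to \Fil^{j-1} \mcV \otimes \Omega(D)]. \notag
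\end{align}
We set $H_{\log} := \mbH^1(B, \mcC)$ and $H_c := \mbH^1(B, \mcC(-D))$. The \emph{parabolic cohomology} is
\begin{align}
H := \mr{Im}(H_c \to H_{\log}),
\end{align}
with the filtration induced from $H_{\log}$.

\begin{prop} \label{PropHodge}
\begin{itemize}
\item[(i)] The modules $\gr^j H$ are locally free of rank $h^j$ and commute with base change. More precisely,
\begin{align*}
\gr^0 H &= H^1(B, \mcL^{-n}), \\
\gr^j H &= H^0(R, \mcL^{2j-2-n} \otimes \Omega) \quad (1 \leq j \leq n), \\
\gr^{n+1} H &= H^0(B, \mcL^n \otimes \Omega).
\end{align*}
\item[(ii)] The cup product induces a perfect, symmetric or alternating pairing $\langle\, ,\, \rangle$ on $H$, with $(\Fil^j)^\perp = \Fil^{n+2-j}$.
\item[(iii)] If $A$ is an algebraically closed field and $1 \leq j \leq n$, then the pairing $\gr^j H \times \gr^{n+1-j} H \to A$ is the orthogonal sum, over $x \in R$, of perfect pairings between the lines supported at $x$.
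\end{itemize}
\end{prop}

\begin{proof}
We have $\gr^0 \mcC = \mcL^{-n}$ and $\gr^{n+1} \mcC = \mcL^n \otimes \Omega(D)[-1]$. For $1 \leq j \leq n$, the differential of $\gr^j \mcC$ is $j$ times (\ref{EqKS}). This complex is therefore quasi-isomorphic to $(\mcL^{2j-2-n} \otimes \Omega)|_R[-1]$. As $\deg \mcL^n > 0$, all these complexes have cohomology only in degree $1$, and so do their twists by $\mcO(-D)$. Thus both spectral sequences degenerate, and $H_{\log}$ and $H_c$ have locally free graded pieces which commute with base change.

The module $H$ is the kernel of $H_{\log} \to \mbH^1(\mcC|_D)$. Since $D \cap R = \emptyset$, the target is $H^0(D, \mcL^n \otimes \Omega(D))$. The submodule $\Fil^{n+1} H_{\log}$ already surjects onto it, because $H^1(B, \mcL^n \otimes \Omega) = 0$. This proves (i). It also shows that $H_c \to H$ is surjective on every graded piece.

The cup product $H_c \times H_{\log} \to A$ is symmetric or alternating on $H_c \times H_c$, so it descends to $H$. It vanishes on $\Fil^j \times \Fil^{n+2-j}$. On $\gr^j H \times \gr^{n+1-j} H$ it is Grothendieck--Serre duality for the $\mcO_B$-linear complexes above. This gives (ii). Classes with disjoint supports are orthogonal under this duality, whence (iii).
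\end{proof}

For $1 \leq j \leq n+1$ we write
\begin{align}
\rho_j \colon \gr^j H \longrightarrow H^0(R, \mcL^{2j-2-n} \otimes \Omega)
\end{align}
for the isomorphism in (i) if $j \leq n$, and for restriction to $R$ if $j = n+1$.

\subsection{The contribution of level one} \label{SSold}

From now on we assume that $p \nmid d$ if $s > 0$. Apply the preceding construction to $\mcM$ itself. Here $R$ is empty, so the resulting module has just two graded pieces, $\gr^0$ and $\gr^{n+1}$, both of rank $s$. Pull-back to $B$ multiplies its pairing by the degree $24d$ of $B \to \mcM$, which is a unit if $s>0$. Its image $H^{\mr{old}}$ is therefore a filtered orthogonal direct summand:
\begin{align} \label{EqDec}
H = H^{\mr{old}} \oplus H^{\mr{new}}, \qquad H^{\mr{new}} := (H^{\mr{old}})^\perp.
\end{align}
The ranks of the graded pieces of $H^{\mr{new}}$ are the multiplicities listed in Theorem \ref{ThA}.

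Let $A[a,b]_m$ be the module of polynomials in $a,b$ that are homogeneous of weight $m$, where $a$ and $b$ have weights $4$ and $6$. The cusp forms of weight $n+2$ are the elements of $\Delta \cdot A[a,b]_{n-10}$. By (\ref{EqKS}),
\begin{align} \label{EqOld}
\Fil^{n+1} H^{\mr{old}} = A[a,b]_{n-10} \cdot w.
\end{align}

In a family over a smooth base, $H$ carries the Gauss--Manin connection $\nabla$. It satisfies Griffiths transversality and respects both the pairing and (\ref{EqDec}).

\subsection{The graded Gauss--Manin connection}

Take $A = \mbK$. For $\partial \in \mr{Der}(\mbK)$, let $\theta_\partial \colon \gr^j H \to \gr^{j-1} H$ be the map induced by $\nabla_\partial$.

\begin{lemma} \label{LemTheta}
For $2 \leq j \leq n+1$ and $\alpha \in \gr^j H$, we have
\begin{align}
\rho_{j-1}(\theta_\partial \alpha) = \pm (j-1)\, \kappa(\partial)\, \rho_j(\alpha).
\end{align}
In particular, $\theta_\partial \alpha = 0$ for all $\partial$ if and only if $\rho_j(\alpha) = 0$.
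\end{lemma}

\begin{proof}
The Gauss--Manin connection is the connecting map obtained by filtering the absolute de Rham complex of $\mcV$ by differentials from the base. After passing to graded pieces for the Hodge filtration, it comes from a morphism $\gr^j \mcC \to \gr^{j-1} \mcC$ in the derived category of $\mcO_B$-modules. For $j \geq 2$ both complexes are quasi-isomorphic to sheaves placed in degree $1$, so this morphism can be computed locally.

Near $R$, represent a section by $v\, dz$, where $v \in \gr^{j-1} \mcV$ and $z$ is a relative \'etale coordinate. Its absolute graded differential is $(j-1)\, v\, (c\widetilde{w}/\Delta) \wedge dz$. Contracting with the lift of $\partial$ that kills $z$ and restricting to $R$ gives the formula. The last assertion follows from Proposition \ref{PropR}, (ii), and $0 < j-1 < p$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Horizontal subspaces and the Hodge filtration}

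We now prove the transversality theorem. The base ring in this section is $\mbK$. A $\mbK$-subspace of $H$ is \emph{horizontal} if it is stable under $\nabla_\partial$ for every $\partial \in \mr{Der}(\mbK)$.

\subsection{A characterization of forms of level one}

Let $Z$ be the $\mathbb{G}_m$-torsor of trivializations of $\mcL$ over $B_{S_{\mbF_p}}$. Sections of $\mcL^m$ are functions of weight $m$ on $Z$. In particular we have a morphism
\begin{align*}
Z \longrightarrow S_{\mbF_p} \times \mathbb{A}^2
\end{align*}
with coordinates $(a,b)$. Its relative Jacobian is $2w$, so it is \'etale away from $R$. Consequently, the $\mbK$-linear derivations $\partial_a, \partial_b$ of $\mbK(a,b)$ extend uniquely to the function field of $Z$. Likewise, each $\partial \in \mr{Der}(\mbK)$ has a unique extension $\widehat{\partial}$ which kills $a$ and $b$. The operators $\widehat{\partial}$ commute with $\partial_a$ and $\partial_b$. A function $\phi$ of weight $m$ satisfies Euler's identity
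\begin{align} \label{EqEuler}
m\phi = 4a\, \partial_a \phi + 6b\, \partial_b \phi.
\end{align}

\begin{lemma} \label{LemPoly}
Let $m < p$, and let $Q \subseteq H^0(B_\mbK, \mcL^m)$ be a $\mbK$-subspace stable under all the $\widehat{\partial}$. Then $Q \subseteq \mbK[a,b]_m$.
\end{lemma}

\begin{proof}
We argue by induction on $m$, the case $m \leq 0$ being clear.

Recall that $S$ is open in a vector bundle over $Y$. A section $a_1$ of $\mcL^4$ defined over $Y_{\mbF_p}$ gives a vector field $\partial$ on $S_{\mbF_p}$, namely translation in the direction $(a_1, 0)$. Since $Z$ is pulled back from $Y$, this vector field has a product lift $\partial^0$ to $Z$. The lift preserves $H^0(B_\mbK, \mcL^m)$ and satisfies $\partial^0 a = a_1$ and $\partial^0 b = 0$. Therefore
\begin{align*}
\partial^0 = \widehat{\partial} + a_1 \partial_a.
\end{align*}
It follows that $a_1 \partial_a \phi$ is regular for every $\phi \in Q$. As $\mcL^4$ is generated by the sections $a_1$, we obtain $\partial_a Q \subseteq H^0(B_\mbK, \mcL^{m-4})$. In the same way, $\partial_b Q \subseteq H^0(B_\mbK, \mcL^{m-6})$.

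The subspaces $\partial_a Q$ and $\partial_b Q$ are again stable under all the $\widehat{\partial}$. By induction they consist of polynomials in $a,b$. Since $0 < m < p$, the assertion follows from (\ref{EqEuler}).
\end{proof}

\begin{prop} \label{PropOld}
Every horizontal subspace $K \subseteq \Fil^2 H$ is contained in $H^{\mr{old}}$.
\end{prop}

\begin{proof}
Suppose that $K \subseteq \Fil^j H$ with $2 \leq j \leq n+1$. Since $K$ is horizontal, every $\theta_\partial$ kills its image in $\gr^j H$. By Lemma \ref{LemTheta}, so does $\rho_j$. For $j \leq n$ this means that $K \subseteq \Fil^{j+1} H$. Hence $K \subseteq H^0(B_\mbK, \mcL^n \otimes \Omega)$, and the case $j = n+1$ shows that its elements vanish on $R$. Thus $K = Q \cdot w$ for a subspace $Q \subseteq H^0(B_\mbK, \mcL^{n-10})$.

We claim that
\begin{align} \label{EqGM}
\nabla_\partial(\phi\, w) = \widehat{\partial}(\phi)\, w \qquad (\phi \in Q).
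\end{align}
Indeed, $\phi \widetilde{w}$ is a global absolute $\mcV$-valued form lifting $\phi w$. Hence $\nabla_\partial(\phi w)$ is the class of the global relative form obtained by contracting $\nabla(\phi \widetilde{w})$ with local lifts of $\partial$. This form does not depend on the lifts, so it can be computed on $Z$, away from $D \cup R$, using $\widehat{\partial}$. There we have $\phi \widetilde{w} = \phi \eta$, where
\begin{align*}
\eta := (dx/y)^{n} \otimes (2a\, db - 3b\, da).
\end{align*}
Both $\eta$ and $\nabla \eta$ are pulled back from the $(a,b)$-plane, so their contractions with $\widehat{\partial}$ vanish. The contraction of $d\phi \wedge \eta + \phi \nabla \eta$ is therefore $\widehat{\partial}(\phi) \eta$. This proves (\ref{EqGM}).

Since $H^0(B_\mbK, \mcL^n \otimes \Omega(D))$ injects into $H_{\log}$, formula (\ref{EqGM}) shows that $Q$ is stable under all the $\widehat{\partial}$. We conclude by Lemma \ref{LemPoly} and (\ref{EqOld}).
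\end{proof}

\subsection{The transversality theorem}

In this subsection $\Fil$ and $\perp$ refer to $H^{\mr{new}}$.

\begin{thm} \label{ThTrans}
Let $N \subseteq H^{\mr{new}}$ be a horizontal subspace, and let $1 \leq i \leq n+1$. Then $N \cap \Fil^i = 0$ or $N + \Fil^i = H^{\mr{new}}$.
\end{thm}

\begin{proof}
Put $i' := n+2-i$ and
\begin{align*}
K := N \cap \Fil^i, \qquad K' := N^\perp \cap \Fil^{i'} = (N + \Fil^i)^\perp.
\end{align*}
We must show that $K = 0$ or $K' = 0$. The subspace $N^\perp$ is horizontal as well, so $(N,i)$ and $(N^\perp, i')$ play symmetric roles.

We first show that
\begin{align} \label{EqProd}
\rho_i(\alpha) \cdot \rho_{i'}(\beta) = 0 \qquad (\alpha \in K, \ \beta \in K').
\end{align}
As $i + i' \geq 3$, we may assume for this purpose that $i \geq 2$. Then $i-1$ and $i'$ both lie in $\{1, \ldots, n\}$. Since $\nabla_\partial \alpha \in N$, we have
\begin{align*}
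\langle \theta_\partial \alpha, \beta \rangle = \langle \nabla_\partial \alpha, \beta \rangle = 0
\end{align*}
for every $\partial$. The left-hand side is linear in $\partial$, so we may extend scalars to $\overline{\mbK}$. By Proposition \ref{PropR}, (ii), we can then choose $\partial$ so that the support of $\kappa(\partial)$ is any prescribed point $x \in R$. Lemma \ref{LemTheta} and Proposition \ref{PropHodge}, (iii), show that $\rho_i(\alpha) \rho_{i'}(\beta)$ vanishes at $x$. This proves (\ref{EqProd}).

By Proposition \ref{PropR}, (i), the two factors in (\ref{EqProd}) belong to one-dimensional vector spaces over a field. Hence $\rho_i(K) = 0$ or $\rho_{i'}(K') = 0$. By symmetry we may assume that $\rho_i(K) = 0$, where now $i = 1$ is allowed.

If $i \leq n$, then $K \subseteq \Fil^{i+1}$, so $\nabla_\partial K \subseteq \Fil^i$ by Griffiths transversality. If $i = n+1$, the inclusion $\nabla_\partial K \subseteq \Fil^i$ follows from Lemma \ref{LemTheta}. In both cases
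\begin{align*}
\nabla_\partial K \subseteq N \cap \Fil^i = K \quad \text{and} \quad K \subseteq \Fil^2.
\end{align*}
Proposition \ref{PropOld} now gives $K \subseteq H^{\mr{old}} \cap H^{\mr{new}} = 0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The slopes of Frobenius}

In this last section we apply Theorem \ref{ThTrans} to the conjugate filtration and deduce Theorems \ref{ThA} and \ref{ThB}. The estimates follow the pattern of \cite{Maz} and \cite{Fal}. We include their proofs, because the weight $n+1$ can be as large as $p$.

\subsection{The crystalline Frobenius} \label{SSFrob}

Let $A$ be $W(\mbF_q)$ or the $p$-adic completion of a smooth $\mbZ_p$-algebra, with a lift $\sigma$ of Frobenius. Fix a simple datum over $A$. We recall two standard facts.

First, $\mcH$ is a logarithmic $F$-crystal (cf.~\cite{Ka2}, \cite{Sch}, \cite{Fal}). For each local lift $F$ of Frobenius on the formal completion of $B$, compatible with $\sigma$ and satisfying $F^*D = pD$, there is a horizontal map $\varphi_F \colon F^* \mcH \to \mcH$ which multiplies the symplectic form by $p$. If $e_1$ generates $\mcL$ and $(e_1, e_0)$ is a local basis of $\mcH$, then $(p^{-1} \varphi_F(e_1), \varphi_F(e_0))$ is again a basis. The maps attached to two lifts are related by Taylor's formula. They induce a $\sigma$-linear horizontal endomorphism $\Phi$ of $H$ with
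\begin{align} \label{EqPhiPair}
\langle \Phi x, \Phi y \rangle = p^{n+1} \sigma \langle x, y \rangle.
\end{align}
It preserves $H^{\mr{old}}$ by functoriality, and hence preserves $H^{\mr{new}}$.

Second, for $A = W(\mbF_q)$ and $q = p^r$, we have
\begin{align} \label{EqTrace}
L(\Sym^n E, T) = \det(1 - T \Phi^r \mid H[1/p]).
\end{align}
Indeed, by the comparison theorem of \cite{BC} and duality, $H_c[1/p]$ is the compactly supported rigid cohomology of $B \setminus D$ with coefficients in $\mcV$. By the trace formula \cite{EL}, it computes the Euler product over $B \setminus D$. The kernel of $H_c \to H$ is $\mbH^0(\mcC|_D)$, which accounts for the Euler factors of the Tate curves at $D$. The factor of (\ref{EqTrace}) coming from $H^{\mr{old}}$ is the product over eigenforms in (\ref{EqFactor}) (cf.~\cite{De1}, \cite{Sch}). Thus $H^{\mr{new}}$ computes $L^{\mr{new}}$.

\begin{lemma} \label{LemDiv}
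\begin{itemize}
\item[(i)] $\Phi(\Fil^j H) \subseteq p^j H$ for $0 \leq j \leq p-1$.
\item[(ii)] At each geometric point of $\mr{Spec}(A/p)$, the map $\gr^0 H \to H$ induced by $\Phi$ is injective.
\end{itemize}
\end{lemma}

\begin{proof}
Cover $B$ by affine open sets $U_\mu$ with Frobenius lifts $F_\mu$. A class in $\Fil^j H$ is represented by a \v{C}ech cocycle $(v_{\mu\nu}, \omega_\mu)$, with $v_{\mu\nu} \in \Fil^j \mcV$ and $\omega_\mu \in \Fil^{j-1} \mcV \otimes \Omega(D)$. Its image under $\Phi$ is made of three kinds of terms. The terms $\varphi(v_{\mu\nu})$ are divisible by $p^j$. So are the terms $(\varphi \otimes dF_\mu)(\omega_\mu)$, because $dF_\mu$ is divisible by $p$. The remaining terms come from the change of lift. Locally they have the form
\begin{align*}
\pm \sum_{m \geq 1} \frac{y^m}{m!}\, \varphi\bigl(\nabla_\xi^{m-1}(\omega_\mu(\xi))\bigr), \qquad y \in p\mcO,
\end{align*}
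where $\xi$ is dual to $dz$ or $d\log z$, and $y$ is $F_\mu z - F_\nu z$ or $\log(F_\mu z/F_\nu z)$, respectively. The $m$-th summand has valuation at least
\begin{align*}
m - v_p(m!) + \max(j-m, 0).
\end{align*}
As $m - v_p(m!) \geq \min(m, p-1)$, this is at least $j$ when $j \leq p-1$. This proves (i).

Modulo $p$, only the terms $\varphi(v_{\mu\nu})$ survive. The map in (ii) is therefore the composite
\begin{align*}
H^1(B, \mcL^{-n}) \longrightarrow H^1(B, \mcV^\nabla) \longrightarrow \mbH^1(B, \mcC),
\end{align*}
where $\mcV^\nabla := \mr{Ker}(\nabla)$. The second arrow is injective, since $\mcC$ is concentrated in nonnegative degrees. The Kodaira--Spencer map is nonzero, so the $p$-curvature of $\mcH$ is nonzero and nilpotent by Katz's formula \cite[Theorem 3.2]{Ka1}. Since $n < p$, the $p$-curvature of $\mcV$ is generically a single Jordan block. All horizontal sections of $\mcV$ thus lie in the line subbundle $\varphi(F^* \mcL^{-n})$, which carries the canonical connection. By Cartier descent, $\mcL^{-n} \to \mcV^\nabla$ is bijective, and hence so is the first arrow.
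\end{proof}

\subsection{The conjugate filtration}

After localizing $A$, choose a basis $\{e\}$ of $H^{\mr{new}}$ adapted to the Hodge filtration, and let $l(e) \in \{0, \ldots, n+1\}$ be the filtration degree of $e$. For $l(e) \leq n$, Lemma \ref{LemDiv}, (i), allows us to put
\begin{align*}
u_e := p^{-l(e)} \Phi(e) \in H^{\mr{new}}.
\end{align*}
For $1 \leq i \leq n+1$, let $N_i \subseteq H^{\mr{new}}/p$ be the span of the $u_e$ with $l(e) < i$. Let $m_i$ be the number of such $e$, and $t_i$ the sum of their degrees $l(e)$. The points $(m_i, t_i)$ are the successive vertices of the Hodge polygon of $H^{\mr{new}}$.

\begin{prop} \label{PropConj}
\begin{itemize}
\item[(i)] $N_i$ is a horizontal subbundle of $H^{\mr{new}}/p$ of rank $m_i$.
\item[(ii)] Let $A = W(\mbF_q)$ and $i \leq p-1$. On the interval $[0, m_i]$, the Newton polygon of $H^{\mr{new}}$ lies on or above its Hodge polygon. If $N_i \cap \Fil^i = 0$ in $H^{\mr{new}}/p$, then it passes through $(m_i, t_i)$.
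\end{itemize}
\end{prop}

\begin{proof}
Let $\{e^*\}$ be the dual basis, so that $e^* \in \Fil^{n+1-l(e)}$. If $l(e) \geq 1$, then $n+1-l(e) \leq p-1$, so $u_e^* := p^{l(e)-n-1} \Phi(e^*)$ lies in $H^{\mr{new}}$. By (\ref{EqPhiPair}), we have $\langle u_{e'}, u_e^* \rangle = \delta_{e e'}$. Hence a linear relation among the $u_e$ at a geometric point of $\mr{Spec}(A/p)$ can involve only those with $l(e) = 0$. These are independent by Lemma \ref{LemDiv}, (ii). Thus $N_i$ is a subbundle of rank $m_i$.

Write $\nabla e = \sum_{e'} e' \otimes \omega_{e'e}$, where $l(e') \geq l(e) - 1$. Since $\Phi$ is horizontal,
\begin{align*}
\nabla u_e = \sum_{e'} p^{1-l(e)} \Phi(e') \otimes p^{-1} \sigma^* \omega_{e'e}.
\end{align*}
The forms $p^{-1} \sigma^* \omega_{e'e}$ are integral. The terms with $l(e') \geq l(e)$ vanish modulo $p$ by Lemma \ref{LemDiv}, (i), and in the others $p^{1-l(e)} \Phi(e') = u_{e'}$. This proves (i).

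For (ii), recall that the sum of the $m$ smallest slopes of $\Phi$ is the smallest slope of $\bigwedge^m \Phi$ (cf.~\cite{Ka3}). The first assertion then follows from Lemma \ref{LemDiv}, (i). Now take $m = m_i$, and let $\varepsilon$ be the wedge product of the $e$ with $l(e) < i$. The operator $\Psi := p^{-t_i} \bigwedge^m \Phi$ is integral. Since $\Phi(\Fil^i) \subseteq p^i H$, it kills modulo $p$ all wedge products of basis vectors other than $\varepsilon$. It sends $\varepsilon$ to the wedge product of the corresponding $u_e$. If $N_i \cap \Fil^i = 0$, the coefficient of $\varepsilon$ in this product is a unit. Then $\Psi$ is not nilpotent modulo $p$, so its smallest slope is $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThA}]
Let $A$ be the $p$-adic completion of the coordinate ring of $S$, which we shrink so that an adapted basis exists. Put $n' := \lfloor (n+1)/2 \rfloor$. Then $n' + 1 \leq \min(n+1, p-1)$.

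Let $1 \leq i \leq n'+1$. By Proposition \ref{PropConj}, (i), the generic fiber of $N_i$ is horizontal, and its dimension is complementary to that of $\Fil^i$. By Theorem \ref{ThTrans}, it is a complement of $\Fil^i$. This remains true, for all these $i$, at every point of a dense open subscheme of $S_{\mbF_p}$. Let $\mcU$ be the image of that subscheme in $\mcW_{g,d}$. It is open and dense.

Slopes do not change under finite extensions of $\mbF_q$, so we may assume that $E \in \mcU(\mbF_q)$ comes from an $\mbF_q$-point of this subscheme. Specialize along the unique lift $A \to W(\mbF_q)$ of that point which is compatible with $\sigma$. By Proposition \ref{PropConj}, (ii), and convexity, the Newton and Hodge polygons of $H^{\mr{new}}$ agree on $[0, m_{n'+1}]$. Thus each of $0, \ldots, n'$ is a slope with at least the asserted multiplicity. By the symmetry $\lambda \mapsto n+1-\lambda$ of the slopes, the same holds for $n+1-n', \ldots, n+1$. These two ranges cover $\{0, \ldots, n+1\}$, and the asserted multiplicities add up to the rank of $H^{\mr{new}}$. The theorem follows from (\ref{EqTrace}).
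\end{proof}

\subsection{Arbitrary symmetric powers} \label{SSlast}

We now allow any $n \geq 1$. Let $n_0 \in \{1, \ldots, p-1\}$ be congruent to $n$ modulo $p-1$. Let $\nu$ be the number of non-ordinary normalized cuspidal eigenforms of level one and weight $n_0 + 2$.

\begin{prop} \label{PropUnit}
Suppose that $p \nmid d$. For $E$ general in $\mcW_{g,d}$, the slope $0$ occurs in $L(\Sym^n E, T)$ with multiplicity $n_0 d + g - 1 - \nu$.
\end{prop}

\begin{proof}
For a closed point $x \in B$, let $a_x \in \mbZ$ be the trace of Frobenius on $H^1_\ell(E)^{I_x}$. In each of the ordinary, supersingular and multiplicative cases, the Euler factor at $x$ is congruent to $(1 - a_x^n T^{\deg x})^{-1}$ modulo $p$. Since $a_x^n \equiv a_x^{n_0}$, we obtain
\begin{align*}
L(\Sym^n E, T) \equiv L(\Sym^{n_0} E, T) \pmod p.
\end{align*}
The multiplicity of the slope $0$ is the degree of this reduction, so we may assume that $n = n_0$. In (\ref{EqFactor}), the first factor contributes $nd + g-1-s$ by Theorem \ref{ThA}, and the second contributes $s - \nu$.
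\end{proof}

\begin{proof}[Proof of Theorem \ref{ThB}]
If (a) holds, then Proposition \ref{PropUnit} gives $n_0 d - \nu = nd$. Since $n_0 \leq n$, this forces $n = n_0$ and $\nu = 0$, which is (b). Conversely, assume (b). The product over eigenforms in (\ref{EqFactor}) then has the slopes $0$ and $n+1$, each with multiplicity $s$. Adding the slopes given by Theorem \ref{ThA}, we obtain the multiplicities (\ref{EqHodge}).
\end{proof}

\begin{thebibliography}{LLSTT}

\bibitem[BC]{BC} F. Baldassarri, B. Chiarellotto, \emph{Algebraic versus rigid cohomology with logarithmic coefficients}, in: Barsotti Symposium in Algebraic Geometry, Academic Press, 1994.

\bibitem[Buz]{Buz} K. Buzzard, \emph{Questions about slopes of modular forms}, Ast\'erisque \textbf{298} (2005).

\bibitem[CD]{CD} D. Cox, R. Donagi, \emph{On the failure of variational Torelli for regular elliptic surfaces with a section}, Math. Ann. \textbf{273} (1986).

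\bibitem[De1]{De1} P. Deligne, \emph{Formes modulaires et repr\'esentations $\ell$-adiques}, S\'eminaire Bourbaki, exp. 355 (1969).

\bibitem[De2]{De2} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[DK]{DK} V. Drinfeld, K. Kedlaya, \emph{Slopes of indecomposable $F$-isocrystals}, Pure Appl. Math. Q. \textbf{13} (2017).

\bibitem[EL]{EL} J.-Y. \'Etesse, B. Le Stum, \emph{Fonctions $L$ associ\'ees aux $F$-isocristaux surconvergents I}, Math. Ann. \textbf{296} (1993).

\bibitem[Fal]{Fal} G. Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in: Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.

\bibitem[Ill]{Ill} L. Illusie, \emph{Ordinarit\'e des intersections compl\`etes g\'en\'erales}, in: The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[Ka1]{Ka1} N. Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. \textbf{18} (1972).

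\bibitem[Ka2]{Ka2} N. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, in: Lecture Notes in Math. \textbf{350}, Springer, 1973.

\bibitem[Ka3]{Ka3} N. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque \textbf{63} (1979).

\bibitem[Kob]{Koz} N. Koblitz, \emph{$p$-adic variation of the zeta-function over families of varieties defined over finite fields}, Compositio Math. \textbf{31} (1975).

\bibitem[LLSTT]{LLSTT} K.-F. Lai, I. Longhi, T. Suzuki, K.-S. Tan, F. Trihan, \emph{On the $\mu$-invariants of abelian varieties over function fields of positive characteristic}, Algebra Number Theory \textbf{15} (2021).

\bibitem[Maz]{Maz} B. Mazur, \emph{Frobenius and the Hodge filtration}, Bull. Amer. Math. Soc. \textbf{78} (1972).

\bibitem[Og1]{Og1} A. Ogus, \emph{Elliptic crystals and modular motives}, Adv. Math. \textbf{162} (2001).

\bibitem[Og2]{Og2} A. Ogus, \emph{On the Hasse locus of a Calabi--Yau family}, Math. Res. Lett. \textbf{8} (2001).

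\bibitem[Sch]{Sch} A. J. Scholl, \emph{Modular forms and de Rham cohomology; Atkin--Swinnerton-Dyer congruences}, Invent. Math. \textbf{79} (1985).

\bibitem[SB]{SB} N. I. Shepherd-Barron, \emph{Generic Torelli and local Schottky theorems for Jacobian elliptic surfaces}, Compositio Math. \textbf{159} (2023).

\bibitem[Wan]{Wan} D. Wan, \emph{Newton polygons of zeta functions and $L$ functions}, Ann. of Math. \textbf{137} (1993).

\end{thebibliography}

\end{document}
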